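\documentclass[leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{itheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\mult}{mult}
\title{\bf\boldmath $K_4$ of arithmetic surfaces and Beilinson's regulator for curves of gonality at most four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $\mathfrak X$ be a regular proper arithmetic surface whose generic fibre $C$ is a geometrically connected curve of genus $g$ over a number field $K$. The class field theory of Bloch \cite{Bl} and Kato--Saito \cite{KS} shows that $K_0(\mathfrak X)$ is finitely generated, and Schmidt \cite{Sc} extended that theory to relative $K$-groups and tame coverings. These results are two-dimensional versions of the finiteness of ideal and ray class groups. The two-dimensional version of Borel's theorem on the higher $K$-groups is a conjecture of Beilinson \cite{Be1}. In weight three it predicts that the regulator
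\[
\reg_C:K_4^{(3)}(C)\otimes\R\longrightarrow H^1(C(\C),\R(2))^+
\]
is bijective. Here $C(\C)$ is taken over all embeddings of $K$, so the target has dimension $g[K:\Q]$. Using Eisenstein series, Beilinson \cite{Be2} proved the

\medskip\noindent{\bf Theorem.} {\it The map $\reg_C$ is surjective for modular curves.}

\medskip\noindent
Deninger \cite{De} proved the same for elliptic curves over $\Q$ with complex multiplication. Explicit elements were constructed by de Jeu \cite{dJ} on some elliptic curves, by Brunault \cite{Br} on modular curves, and by Brunault, Lilienfeldt and Nemoto \cite{BLN} on Fermat curves. All of these constructions use special units or torsion points, which a general curve does not have. In this paper we prove

\begin{itheorem}\label{main}
Let $C$ be a smooth projective geometrically connected curve over a number field $K$. If $C_{\bar K}$ has gonality at most four, then $\reg_C$ is surjective. In particular, $\reg_C$ is surjective for every curve of genus at most six over every number field.
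\end{itheorem}

It follows that $K_4(\mathfrak X)$ has rank at least $g[K:\Q]$ for these curves (corollary~\ref{rank}). Theorem~\ref{main} will be deduced from

\begin{itheorem}\label{tri}
Suppose that $\bar K(C)=\bar K(t,\theta)$ with
\[
p(\theta)=A(t)\,\theta+B(t),
\]
where $p,A,B$ are polynomials, $\deg p\ge2$ and $A\ne0$. Then $\reg_C$ is surjective.
\end{itheorem}

\noindent{\bf Remarks.}
1. We prove only the existence half of Beilinson's conjecture, and only in weight three. We obtain no upper bound for the rank and no relation with $L$-values. The method does not apply to a general curve of genus at least seven.

\smallskip\noindent
2. We write down a family of polylogarithmic symbols depending on three parameters. A combination of them is a cocycle if certain algebraic numbers satisfy multiplicative relations, and such relations abound when those numbers have only small prime factors. Counting of this kind was used by Zagier \cite{Za} to find elements in Bloch groups of number fields. The difficulty is to show that the regulator does not vanish. Section~\ref{periods} does this when the finite primes are ignored, and sections~\ref{fact}--\ref{proof} show that the finite primes make no difference.

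\smallskip\noindent
3. The second step is a spectral argument in the spirit of Garland \cite{Ga}. We use box norms and the ``$W$-trick'' as in \cite{GT}. The passage from a cut norm to an operator norm, by Grothendieck's inequality and deletion of a small set, is taken from \cite{ACH}.

\section{Results from the work of Goncharov, de Jeu and others}

\noindent\underline{1. Symbols and $K_4$.}

\medskip
Let $C$ be a smooth projective geometrically connected curve over a number field $L$, with function field $F$. A {\it symbol} is a formal $\Q$-linear combination of expressions $[f]\otimes g$ with $f\in F-\{0,1\}$ and $g\in F^\times$. Let $D$ be the Bloch--Wigner dilogarithm and put $[0]=[1]=[\infty]=0$. We extend the following linearly:
\begin{align*}
d([f]\otimes g)&=f\wedge(1-f)\wedge g\in\textstyle\bigwedge^3(F^\times\otimes\Q),\\
\partial_P([f]\otimes g)&=\ord_P(g)\,[f(P)],\\
r([f]\otimes g)&=D(f)\,d\arg g\\
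&\quad+\tfrac13\log|g|\,\big(\log|f|\,d\log|1-f|-\log|1-f|\,d\log|f|\big).
\end{align*}
On $C(\C)$ one has $dr(\xi)=r_3(d\xi)$, where $r_3(f\wedge g\wedge h)$ is the sum of the cyclic permutations of $\frac23\log|f|\,d\log|g|\wedge d\log|h|$. This form is integrable. If $U$ is a real $2$-chain whose boundary avoids the singularities, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_{\partial U}r(\xi)=\int_Ur_3(d\xi)+2\pi\sum_P\mult_P(U)\,D(\partial_P\xi).
\end{equation}

\begin{theorem}[{\cite[\S\S4,5]{dJ}, \cite[Thm.~3.3]{Go}, \cite{Bo}; see also \cite{BdJ}}]\label{dejeu}
Let $\xi$ be a symbol with $d\xi=0$, all of whose zeros and poles are $L$-rational.
\begin{itemize}
\item[\rm(i)] Each $\partial_P\xi$ defines an element of $K_3(L)\otimes\Q$, linearly in $\xi$. Its Borel regulator is given, up to a universal non-zero factor, by the values of $D$ at the embeddings of $L$. The Borel regulator is injective on $K_3(L)\otimes\R$.
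\item[\rm(ii)] If all these elements vanish, then $r(\xi)$ defines a class in $H^1(C(\C),\R)$. Up to a universal non-zero factor, this class is the regulator of an element of $K_4^{(3)}(C)$.
\end{itemize}
\end{theorem}

\noindent\underline{2. Prime elements.}

\medskip
Let $K$ have degree $d$ and ring of integers $\cO$, and let $N$ be the absolute norm.

\begin{theorem}[Mitsui \cite{Mi}, in the form stated in \cite{Ka}]\label{mitsui}
Fix $B>0$. Let $V\subset K\otimes\R$ be an open convex subset of the ball of radius $n$, let $N\mathfrak q\le(\log n)^B$, and let $\alpha\in(\cO/\mathfrak q)^\times$. The sum of $\log N(m)$ over the prime elements $m\in V$ with $m\equiv\alpha\bmod\mathfrak q$ is
\[
c_K\,{\rm vol}(V)/\#(\cO/\mathfrak q)^\times+O\big(n^d\exp(-c\sqrt{\log n})\big),
\]
where $c_K>0$ depends on $K$, and $c>0$ and the implied constant on $K$ and $B$.
\end{theorem}

\noindent\underline{3. Bilinear forms.}

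\begin{theorem}[Grothendieck, see \cite{Pi}]\label{groth}
Let $R$ be a bilinear form on the real functions on two finite sets, with $|R(f,g)|\le\delta\|f\|_\infty\|g\|_\infty$. Then there are probability measures $\alpha,\alpha'$ on these sets such that $|R(f,g)|\le2\delta\|f\|_{L^2(\alpha)}\|g\|_{L^2(\alpha')}$.
\end{theorem}

\section{A family of symbols}\label{symbols}

Let $C$ be as in theorem~\ref{tri}. For a finite extension of $K$, the transfer in $K$-theory corresponds under the regulator to the trace, which is surjective. We may therefore assume that $K$ is totally complex, that $t$ and $\theta$ are defined over $K$, and that $p,A,B$ have coefficients in $\cO$. We may also assume $g\ge1$. Then the polynomials
\[
w_1(t,c)=p(t+c),\qquad w_2(t,c)=A(t)(t+c)+B(t)
\]
are distinct, and each depends on both variables. (If $w_2$ did not depend on $t$, then $t$ would be a polynomial in $\theta$.)

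Let $\Sigma$ contain one embedding $K\to\C$ for each infinite place. We fix real $1$-cycles $\gamma_\sigma$ on $C^\sigma(\C)$, $\sigma\in\Sigma$, which are not all homologous to zero and which avoid the points above $t=\infty$ and above the zeros of $A$. We have to find an element of $K_4^{(3)}(C)$ whose regulator has a non-zero period along $\gamma=\sum\gamma_\sigma$.

Our parameters are triples $x=(a,c,y)$, where $a,c$ are scalars and $y$ is a polynomial of degree $7$. For a set $J$ of at most two of the three parameters, $x_J$ denotes the corresponding part of $x$. Let $e_j$ run through the roots in $T$ of $y(p(T))$ and of $y(A(t)T+B(t))$. The former are constants and carry the sign $+$; the latter are rational functions of $t$ and carry the sign $-$. Put
\[
u=\theta-t-c,\qquad h_j=\theta-e_j,\qquad g_j=t+c-e_j,\qquad f_j=g_j/h_j,
\]
so that $1-f_j=u/h_j$. The equation of $C$ gives
\begin{equation}\label{prod}
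\prod_jh_j^{\pm1}=A_0,\qquad\prod_jg_j^{\pm1}=A_0\,\frac{y(w_1(t,c))}{y(w_2(t,c))},
\end{equation}
where $A_0$ is a fixed constant multiple of $A(t)^7$. We define
\[
\xi(x)=\sum_j\pm\Big([f_j]\otimes(t-a)+\sum_z\ord_z(g_j)\Big[\frac{t-z}{a-z}\Big]\otimes\frac u{h_j}\Big),
\]
where $z$ runs through the affine $t$-line. We have $f_j\wedge(1-f_j)=g_j\wedge(u/h_j)-h_j\wedge u$ and
\[
\sum_z\ord_z(g_j)\,\frac{t-z}{a-z}\wedge\frac{a-t}{a-z}=\frac{g_j}{g_j(a)}\wedge(t-a)+\sum_z\ord_z(g_j)\,(a-z)\wedge(t-z).
\]
Together with \eqref{prod}, this gives
\begin{equation}\label{dxi}
\begin{split}
d\xi(x)={}&\sum_j\pm\Big(\sum_z\ord_z(g_j)\,(a-z)\wedge(t-z)-g_j(a)\wedge(t-a)\Big)\wedge\frac u{h_j}\\
&-A_0\wedge u\wedge(t-a).
\end{split}
\end{equation}

To each pair $J$ we attach a list of {\it values} $\tau(x)$, indexed by data which depend only on $x_J$. Here $\kappa=1,2$.
\begin{itemize}
\item[-] For $J=\{a,c\}$, the numbers $y(w_\kappa(a,c))$.
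\item[-] For $J=\{c,y\}$, the numbers $a-z$, where $z$ is a root of $y(w_\kappa(\cdot,c))$.
\item[-] For $J=\{a,y\}$, the numbers $c-z$, where $z$ is a root of $y(w_\kappa(a,\cdot))$. These are the numbers $g_j(a)$.
\end{itemize}
The affine poles of $g_j$ are zeros of $A$. So \eqref{prod} and \eqref{dxi} show the

\begin{lemma}\label{shape}
The element $d\xi(x)$ is a sum of terms which depend on only two parameters, and of terms $\pm\tau(x)\wedge f\wedge f'$, where $\tau$ is attached to a pair $J$ and $f,f'$ depend only on $x_J$ and the index of $\tau$.
\end{lemma}

The residues of $\xi(x)$ above $t=\infty$ do not depend on $a$. All other residues are sums of multiples of the following expressions, each of which we attach to a single parameter:
\begin{itemize}
\item[-] to $a$, for each zero $P$ of $t-a$, the sum $\sum_j\pm[f_j(P)]$;
\item[-] to $c$, for each affine zero $P$ of $u$, the sum $\sum_{j,z}\pm\ord_z(g_j)\big[\frac{t(P)-z}{a-z}\big]$;
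\item[-] to $y$, for each $j$ and each affine zero or pole $P$ of $h_j$, the sum $\sum_z\ord_z(g_j)\big[\frac{t(P)-z}{a-z}\big]$.
\end{itemize}
We write $D_P(x)$ for the value of $D$ on such an expression.

From now on we also allow $a$, $c$ and the coefficients of $y$ to lie in $K\otimes\R=\C^\Sigma$, and make these definitions at each $\sigma$. Put
\[
G(x)=\sum_\sigma\int_{\gamma_\sigma}r(\xi(x^\sigma)).
\]

\begin{defi}
The {\em elementary functions} attached to a pair $J$ are $1$, the $\log|y(w_\kappa(a,c))^\sigma|$, and the $\log|\tau(x^\sigma)|$ for the values $\tau$ attached to $J$. Those attached to a single parameter are its $D_P(x^\sigma)$. A function on a set of triples is {\em trivial} if it has the form
\[
\sum_J\ \sum_{E\text{ attached to }J}\beta_E(x_J)\,E(x)
\]
with arbitrary real functions $\beta_E$.
\end{defi}

We call $x$ {\it regular} if, near $x$, the cycle $\gamma$ avoids the singularities of $r(\xi)$, the values $\tau$ do not vanish, the roots and points above can be labelled continuously, and $G$ and the elementary functions are real analytic. The regular triples form a dense open set.

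\begin{prop}\label{crit}
Let $X$ be a finite set of regular $K$-rational triples. Suppose that $\eta:X\to\R$ satisfies
\begin{itemize}
\item[\rm(i)] $\sum_x\eta(x)F(x)=0$ for every trivial function $F$;
\item[\rm(ii)] $\sum\tau(x)\otimes\eta(x)=0$ in $\bar K^\times\otimes\R$ for every pair $J$ and every value $\tau$ attached to $J$, the sum being taken over the $x$ with a given $x_J$;
\item[\rm(iii)] $\sum_x\eta(x)G(x)\ne0$.
\end{itemize}
Then some element of $K_4^{(3)}(C)$ has a regulator with non-zero period along $\gamma$.
\end{prop}

\begin{proof}
Choose a number field $L$ over which all the functions, zeros and poles involved are defined. Let $V$ be the space of rational $\eta$ which satisfy (ii) and have sum zero whenever two parameters are fixed. By lemma~\ref{shape}, the symbol $\xi_\eta=\sum\eta(x)\xi(x)$ satisfies $d\xi_\eta=0$ for $\eta\in V$. The residues give a linear map $V\to\bigoplus_PK_3(L)\otimes\Q$; let $V_0$ be its kernel.

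The given $\eta$ lies in $V\otimes\R$. By (i) and theorem~\ref{dejeu}(i) it lies in $V_0\otimes\R$. Hence some $\eta\in V_0$ satisfies (iii), and theorem~\ref{dejeu}(ii) gives an element of $K_4^{(3)}(C_L)$. The form $r(\xi_\eta)$ at an embedding of $L$ depends only on the restriction of that embedding to $K$. So the transfer of this element to $K$ has the required property.
\end{proof}

\section{Periods}\label{periods}

A {\it grid} is a finite product set $\Gamma=\Gamma_a\times\Gamma_c\times\Gamma_y$ of regular triples.

\begin{prop}\label{grid}
There is a grid $\Gamma$ such that the following holds for every grid $\Gamma'$ obtained by moving the elements of $\Gamma_a,\Gamma_c,\Gamma_y$ slightly.
\begin{itemize}
\item[\rm(i)] The function $G$ is not trivial on $\Gamma'$.
\item[\rm(ii)] For each $x\in\Gamma'$ there is a linear relation $F(x)=\sum_{x'\ne x}c_{x'}F(x')$ on $\Gamma'$ which holds for $G$ and for all trivial $F$. Its coefficients depend continuously on $\Gamma'$.
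\end{itemize}
\end{prop}

\begin{proof}
Suppose first that (i) has been achieved. Replace each element of $\Gamma_a,\Gamma_c,\Gamma_y$ by $N$ generic nearby elements. On each of the resulting blocks of $N^3$ triples, $G$ and the trivial functions span a space of dimension $O(N^2)$. For large $N$ there is therefore a relation as in (ii) for one triple of a generic block. By symmetry there is one for every triple. The ranks are locally constant, so the coefficients can be chosen continuously.

Now assume that no grid satisfies (i). Then $G$ is trivial on every grid near which the dimension of the space of trivial functions is constant. We will show that each $\gamma_\sigma$ is a boundary.

\smallskip\noindent{\it A linear system.}
Choose a set $\mathcal Y$ of $2|\Sigma|+2$ polynomials, a large finite set $\mathcal C$ of scalars, and a dense sequence $a_1,a_2,\dots$, all generic in the sense of Baire. Then $G$ is trivial on $\{a_1,\dots,a_N\}\times\mathcal C\times\mathcal Y$ for every $N$. The admissible choices of the coefficients $\beta_E$ with $a\notin J$ form a decreasing sequence of non-empty finite-dimensional affine spaces. So one choice works for all $N$. Subtract the corresponding terms from $G$ and call the result $G'$.

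For fixed $a,c$, regard functions of $y$ as vectors in $\R^{\mathcal Y}$. Let $\Omega_c(a)$ be the exterior product of the vectors $1$ and $\log|y(w_\kappa(a,c))^\sigma|$. For each $a=a_N$, the linear system
\begin{equation}\label{system}
\Omega_c(a)\wedge\Big(G'-\sum_{P\mid a}\alpha_PD_P-\sum_{E\text{ attached to }\{a,y\}}\beta_E(y)E\Big)=0\qquad(c\in\mathcal C)
\end{equation}
has a solution $(\alpha_P,\beta_E(y))$. The number of unknowns does not depend on $\mathcal C$.

Replace $\gamma$ by $\gamma+\partial U$. By \eqref{stokes} and lemma~\ref{shape}, $G$ changes by a trivial function in which $D_P$, for $P\mid a$, has the coefficient $2\pi\mult_P(U)$. After the corresponding change of $G'$, we obtain a system whose solutions correspond to those of \eqref{system}, with $\alpha_P$ replaced by $\alpha_P+2\pi\mult_P(U)$.

Fix $\sigma$. Let $\mathcal A$ be the space of pairs $(a,P)$ with $P\in C^\sigma(\C)$ and $t(P)=a^\sigma$. In each coordinate of $a$ we exclude the branch values of $t$, the zeros of $A$, and the images of the zeros and poles of the functions $u,g_j,h_j$ belonging to $\mathcal C\times\mathcal Y$. Then $\mathcal A$ is a connected manifold. Near any of its points we can move $\gamma$ off the fibres over $a$. The system is then real analytic, and by density it is solvable wherever its matrix has maximal rank.

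Call a point of $\mathcal A$ {\it rigid} if there is a constant such that, at all nearby points of maximal rank, every solution has $\alpha_P$ equal to this constant. This does not depend on how $\gamma$ was moved, and it is expressed by the vanishing of minors. So either all points are rigid or none is.

\smallskip\noindent{\it There are rigid points.}
Since $\mathcal C$ is large, there is a $c_0\in\mathcal C$ whose block of equations can be omitted without lowering the generic rank. Let $P_0$ be an affine zero of $\theta-t-c_0$ on $C^\sigma$, and put $t_0=t(P_0)$. By genericity, $P_0$ is a simple zero, $t$ is unramified over $t_0$, and $A(t_0)\ne0$. Moreover, no other zero or pole of our functions $u,g_j,h_j$ lies over $t_0$.

Let $P$ vary near $P_0$ and the other coordinates of $a$ near general values, and move $\gamma$ off these fibres. The blocks with $c\ne c_0$ are analytic there. Their solutions are therefore affinely spanned by solutions whose entries are quotients of real analytic functions of $a$. Each of these also solves the block $c_0$.

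In that block, only $D_P$ (attached to $a$) and $D_{P_0}$ (attached to $c_0$) are singular. Near $f=1$, the function $D(f)+\arg(f)\log|1-f|$ is analytic. Put $R=y(w_1(a,c_0))^\sigma/y(w_2(a,c_0))^\sigma$; it equals $1$ at $a^\sigma=t_0$. By \eqref{prod} we have, modulo analytic functions,
\[
D_P\equiv-\arg R\cdot\log|a^\sigma-t_0|,\qquad
D_{P_0}\equiv\Big(\arg R+\arg\frac{A_0(a^\sigma)}{A_0(t_0)}\Big)\log|a^\sigma-t_0|.
\]
Let $\alpha_0$ be the constant coefficient with which $D_{P_0}$ was subtracted from $G$. The function $\log|a^\sigma-t_0|$ is not a quotient of analytic functions, so its coefficient in \eqref{system} vanishes:
\[
(\alpha_P-\alpha_0)\ \Omega_{c_0}(a)\wedge\arg R=0.
\]
For general $a$, the numbers $y(w_\kappa(a,c_0))^{\sigma'}$, with $\kappa=1,2$ and $\sigma'\in\Sigma$, are independent complex coordinates of $y$. As $\mathcal Y$ is generic, $\Omega_{c_0}\wedge\arg R$ does not vanish identically. Thus $\alpha_P=\alpha_0$, and the points of $\mathcal A$ near $P_0$ are rigid.

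\smallskip\noindent{\it Conclusion.}
All points are now rigid. Fix the other coordinates of $a$. For the original cycle $\gamma$, we obtain a function $P\mapsto\alpha_P$ which is locally constant outside $\gamma_\sigma$ and a finite set. Near a general point of $\gamma_\sigma$, choose $U$ so that $\gamma+\partial U$ avoids the relevant fibres. Then $\alpha_P+2\pi\mult_P(U)$ is constant across $\gamma_\sigma$. This says that the $2$-chain with multiplicities $\alpha_P/2\pi$ has boundary $\gamma_\sigma$. Since $\sigma$ was arbitrary, we have contradicted the choice of $\gamma$.
\end{proof}

\section{Factorizations}\label{fact}

We fix $\Gamma$ as in proposition~\ref{grid}, and an integer $k$ which is large in terms of $K$, $p$, $A$, $B$ and $\Gamma$. Around the elements of $\Gamma_a,\Gamma_c,\Gamma_y$ we take small disjoint {\it boxes}. We divide $I=[0,1]^\Sigma$ into small equal {\it cubes}. Let $W$ be the product of the prime numbers below a large bound, let $n$ be large, and let $M\in[n^{10},2n^{10}]$ be an integer.

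Put $l=\max\deg w_\kappa$ and $H=\lfloor n^k\exp(k/2)\rfloor$. Let $X$ be the set of triples whose parameters lie in the boxes and have the form
\[
a=a'/M,\qquad c=c'/M,\qquad y(T)=Y(M^lT)/H,
\]
with $a',c'\in\cO$, $Y\in\cO[T]$ and $Y\equiv1\bmod W$. Let $\nu_0$ be the product probability measure on $X$ under which each parameter lies in each of its boxes with equal probability and is uniform there. For $\zeta\in\Gamma$, the symbol $\int_\zeta$ denotes integration over those $x$ which lie in the boxes around $\zeta$. The numbers
\[
b_\kappa=M^lw_\kappa(a,c),\qquad v_\kappa=Y(b_\kappa)=H\,y(w_\kappa(a,c))
\]
lie in $\cO$. Put $\lambda_\kappa(x)=(\log|v_\kappa^\sigma|-k\log n)_\sigma$. For $\zeta=(a,c,y)\in\Gamma$, let $\lambda_\kappa(\zeta)=(\log|y(w_\kappa(a,c))^\sigma|+k/2)_\sigma$ be the limiting value.

From now on, a {\it prime} is a prime element $m\equiv1\bmod W$ of $\cO$ whose {\it size} $s(m)=(\log|m^\sigma|-\log n)_\sigma$ lies in $I$. Let $\varpi$ be the probability measure on the primes which is proportional to $1/N(m)$. By theorem~\ref{mitsui}, sizes and arguments are asymptotically uniform under $\varpi$, and $\varpi(m)N(m)=O_W(\log n)$.

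\medskip
A {\it flag} $\pi$ consists of an index $\kappa$, a prime $m$ and residues of $a'$ and $c'$ modulo $m$. A triple $x$ {\it carries} $\pi$ if it has these residues and $m\mid v_\kappa$. The triples carrying a given flag form a product set. On the {\it flagged triples} $(x,\pi)$ we use the measure
\[
\nu_1(x,\pi)=\nu_0(x)\varpi(m)N(m),
\]
which has mass $1+o(1)$ for each $\kappa$.

A {\it factorization} is a triple $x$ together with ordered decompositions of $v_1$ and $v_2$ into $k$ primes each. We write $m_i$, $1\le i\le2k$, for these primes, $\kappa(i)$ for the index to which $m_i$ belongs, and $\pi_i$ for the resulting flags. A factorization gets the mass
\[
\mu=\nu_0(x)\,c_W^2\,N(v_1v_2)\prod_i\varpi(m_i),\qquad c_W=(2\pi)^{|\Sigma|}/{\rm covol}(W\cO).
\]
The sizes of the factors of $v_\kappa$ add up to $\lambda_\kappa(x)$. Let $\omega^\zeta$ be Lebesgue measure on
\[
\Big\{(s_i)\in I^{2k}:\sum_{\kappa(i)=\kappa}s_i=\lambda_\kappa(\zeta)\text{ for }\kappa=1,2\Big\},
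\]
in the coordinates obtained by omitting one $s_i$ for each $\kappa$. Its marginal densities $\omega_i(s)$ and $\omega_{ij}(s,s')$ are continuous, and they are positive because $k$ is large. Let $\bar\omega_i$ be the function obtained by averaging $\omega_i$ over each cube.

\medskip
For $|J|\le2$, we call $x_J$ a {\it plain face} and $(x_J,\pi)$ a {\it flagged face}. A flagged face with $|J|=2$ is a {\it top face}. Subfaces are obtained by forgetting parameters or the flag. The {\it type} of a face is $J$, together with $\kappa$ if it is flagged. The faces of one type carry the image $\nu$ of $\nu_0$ or $\nu_1$. Functions on faces always refer to one type, and $\|\cdot\|$ is the norm in $L^2(\nu)$.

A {\it step function} is a function $h(x_J,s)$, $s\in I$, which is constant on cubes. We take its norm in $L^2(\nu\times ds)$, and evaluate it on flagged triples by putting $s=s(m)$. To a function $f$ on flagged faces we attach the step function
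\[
\bar f(x_J,s)=\frac1{\nu(x_J)\,{\rm vol}(\square)}\sum_{\pi:\ s(m)\in\square}\nu(x_J,\pi)f(x_J,\pi),
\]
where $\square$ is the cube containing $s$. For a step function $f$ we put $\bar f=f$. The notation $\bar1$ refers to the constant function on flagged faces.

\begin{prop}\label{equi}
Let $\delta>0$. One can choose boxes and cubes of diameter at most $\delta$, the numbers $W$, $n>1/\delta$ and $M$, and a set of {\em bad} faces, with the following properties.

A face with a bad subface is bad. The bad faces of each type have measure at most $\delta$. The factorizations with a bad face or with two associated primes have mass at most $\delta$. On the good plain faces, $|\bar1-1|\le\delta$.

Moreover, for all $\zeta\in\Gamma$ and all functions vanishing on the bad faces, the following hold with an error of at most $\delta\|f\|\|g\|$:
\begin{align}
\int_\zeta f(x,\pi_i)g(x,\pi_i)\,d\mu&\approx\int_\zeta fg\,\bar\omega_i\,d\nu_1,\tag{A}\\
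\int_\zeta f(x,\pi_i)g(x,\pi_j)\,d\mu&\approx\int_\zeta\iint\bar f(x,s)\bar g(x,s')\,\omega_{ij}\,ds\,ds'\,d\nu_0\quad(i\ne j),\tag{B}\\
\int_\zeta fg\,d\nu_1&\approx\int_\zeta\int\bar fg\,ds\,d\nu_0.\tag{C}
\end{align}
In {\rm(A)} and {\rm(B)}, $f$ and $g$ are functions on top faces. In {\rm(C)}, $\kappa$ is fixed, $g$ is a step function, and $f$ is a step function or a function on flagged faces.
\end{prop}

\begin{proof}
{\it Step 1. Reduction to bounded functions.}
It suffices to prove the following, uniformly for $|f|,|g|\le1$ and with no faces excluded:
\begin{itemize}
\item[-] (A) and (B) hold with an arbitrarily small error $\delta'$;
\item[-] the error in (C), the norm $\|\bar1-1\|$, and the mass of the factorizations with associated primes are $o(1)$ as $n\to\infty$.
\end{itemize}
Indeed, apply theorem~\ref{groth} to the difference of the two sides of (A) or (B). Declare a face bad if $\alpha$ or $\alpha'$ exceeds $\nu/\sqrt{\delta'}$ on it. These faces have measure at most $2\sqrt{\delta'}$, and off them the error is at most $2\sqrt{\delta'}\|f\|\|g\|$. Treat (C) in the same way, one cube at a time. Then add the plain faces on which $|\bar1-1|>\delta$ for some $s$, and all faces with a bad subface. The bounded form of (A) controls the mass of the factorizations with a bad face.

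\smallskip\noindent{\it Step 2. Two flags.}
Put $\nu_2(x,\pi,\pi')=\nu_0(x)\varpi(m)\varpi(m')N(mm')$ for triples carrying two flags with non-associated primes. The parameters are equidistributed modulo any product of three primes, with relative error $O(n^{-7})$.

Call $(x,\pi)$ degenerate if, modulo $m$ and as a polynomial in one of $a',c'$, either $b_\kappa$ is constant or $v_\kappa$ is zero. This condition depends only on $\pi$ and $y$, and has $\nu_1$-measure $O(n^{-1})$. A triple carries only $O(1)$ flags, so we may ignore degenerate flags for $\nu_2$ as well.

Let $z,z_0$ be two of the three parameters, with $z$ confined to one box, and let $|h(z,z_0)|\le1$. We claim:

\smallskip
$(*)$ {\it The mean of $h(\cdot,z_0)$ over the set $S$ of those $z$ which are compatible with $\pi$ differs from its mean over the box by $o(1)$ in $L^2(\nu_1)$.}

\smallskip\noindent
This is a version of the dual Tur\'an--Kubilius inequality. Fix $z_0$. For a given $m$ there are $N(m)$ possible sets $S$. A non-zero polynomial of bounded degree has $O(1)$ roots modulo $m$, so each $S$ occurs with a weight $w(S)\ll\varpi(m)/N(m)$. Let $\chi_S$ be the indicator function of $S$, normalized to have mean $1$, minus $1$. The inner product $\langle\chi_S,\chi_{S'}\rangle$ is $O(n^{-7})$ for non-associated primes. For associated primes it is $O(1)$ if $S\ne S'$, and $O(N(m))$ if $S=S'$. Hence $\sum_{S'}w(S')|\langle\chi_S,\chi_{S'}\rangle|=o(1)$, and Schur's test gives $\sum_Sw(S)\langle h,\chi_S\rangle^2=o(1)$. This proves $(*)$. The same proof applies within the part of the box which is compatible with another fixed flag.

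To obtain (C), use $(*)$ to average $g$ successively over those of its parameters which do not occur in $f$. After that, (C) for a function $f$ on flagged faces follows from the definition of $\bar f$.

Next let $f,g$ be functions on top faces, with sets of parameters $J,J'$, and let $\square\ni s$ and $\square'\ni s'$ be cubes. We claim that
\begin{equation}\label{two}
\begin{split}
\int_\zeta f(x,\pi)g(x,\pi')\,&1_{s(m)\in\square}\,1_{s(m')\in\square'}\,d\nu_2\\
&={\rm vol}(\square)^2\int_\zeta\bar f(x,s)\bar g(x,s')\,d\nu_0+o(1).
\end{split}
\end{equation}
For $J=J'$ this is the Chinese remainder theorem in the third parameter. Pairs of associated primes contribute $o(1)$ to the right side, because the numbers of roots are bounded. Now let $J=\{z_0,z_1\}$ and $J'=\{z_0,z_2\}$. Given $z_0,\pi,\pi'$, the parameters $z_1$ and $z_2$ are independent. By $(*)$ we may drop the condition imposed by $\pi'$ when averaging $f$ over $z_1$, and the condition imposed by $\pi$ when averaging $g$ over $z_2$. The Chinese remainder theorem then gives \eqref{two}.

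Taking $f=g=1$ shows that $\bar1$ has second moment $1+o(1)$. Its mean is $1+o(1)$, so $\|\bar1-1\|=o(1)$ for $|J|=2$, and by averaging for all $J$. This also gives (C) for two step functions.

\smallskip\noindent{\it Step 3. The cofactors.}
Let $\rho_j(v)$ be $c_WN(v)$ times the probability that $j$ independent primes have product $v$. Write $\Lambda=\log n$. Then $\rho_j=O_W(\Lambda^k)$. By theorem~\ref{mitsui}, the mean of $\rho_j$ near $v$ on the class $1\bmod W$ is $\varphi_j(v)+o(1)$. Here $\varphi_j(v)$ is the density, at $(\log|v^\sigma|-j\log n)_\sigma$, of a sum of $j$ independent uniform vectors in $I$.

The bound on $\rho_j$ shows that the factorizations with $m_i$ associated to $m_j$ have mass $o(1)$. Indeed, $m_i^2\mid v_\kappa$ has probability $O(N(m_i)^{-2})$, and so does $m_i\mid(v_1,v_2)$, apart from the $O(1)$ primes dividing $M$, for which the bound $O(N(m_i)^{-1})$ suffices.

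Summing $\mu$ over all primes but $m=m_i$ and $m'=m_j$ gives the measure $\rho(u_1)\rho(u_2)\,\nu_2$. Here $u_\kappa$ is the cofactor which remains of $v_\kappa$, and we suppress the indices of $\rho$ and $\varphi$. If the boxes and cubes are small, $\varphi(u_1)\varphi(u_2)$ is uniformly close to the mean of $\omega_{ij}$ over the pair of cubes containing $s(m)$ and $s(m')$. We fix such boxes and cubes. By \eqref{two}, it remains to show that
\[
\Theta=\rho(u_1)\rho(u_2)-\varphi(u_1)\varphi(u_2)
\]
has small correlation with $fg$. The same argument with a single flag proves (A).

Given $\pi$ and $\pi'$, the triple ranges over a product set. Three applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
|\E\,\Theta fg|^8\le\E_{a_1,a_2,c_1,c_2}\Big(\E_y\prod_{\alpha,\beta=1,2}\Theta(a_\alpha,c_\beta,y)\Big)^2.
\end{equation}
We show that the right side is small on average over $\pi$, $\pi'$ and $M$, provided that $W$ is large and then $n$ is large. This allows us to choose $M$.

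Number the eight elements $b_\kappa(a_\alpha,c_\beta)$ as $b_1,\dots,b_8$. The corresponding cofactors are $u_h=Y(b_h)/d_h$, with $d_h\in\{1,m,m',mm'\}$. The product $\Delta=\prod_{h<h'}(b_h-b_{h'})$ is a fixed non-zero polynomial in $a_1',a_2',c_1',c_2',M$. Put $Q=W\,N(mm'\Delta)$. Then $Q\le n^{k_0}$, with $k_0$ independent of $k$. A fixed non-zero integer polynomial vanishes modulo $q$ with probability $O(q^{-c_0})$ for some $c_0>0$. Decreasing $c_0$ if necessary, we get
\begin{equation}\label{div}
{\rm Prob}\big(q\mid Q/W\big)\ll q^{-c_0}+n^{-c_0},
\end{equation}
with a constant independent of $W$ once $n$ is large. (For $q>n$, pass to a prime factor above $\sqrt n$ or to a divisor in $[\sqrt n,n]$.)

Since $\rho\ll\Lambda^k$, we may ignore errors and events of size $\Lambda^{-B}$ with $B$ large. In particular, we may assume that the $b_h$ with $\kappa=1$ are incongruent to those with $\kappa=2$ modulo $m$ and modulo $m'$. We may also assume that $|(b_h-b_{h'})^\sigma|\ge M^l\Lambda^{-B_1}$ for all $h\ne h'$ and all $\sigma$, with a suitable $B_1$. As $y$ varies, each $u_h$ then has bounded density on the class $1\bmod W$, in a region of its natural size. The bound depends on the boxes but not on $W$.

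For $z\in\cO$, add to $Y$ the polynomial
\[
z\,Q\,d_h\prod_{h'\ne h}\frac{T-b_{h'}}{b_h-b_{h'}}.
\]
This preserves the congruences imposed on $Y$. It adds $zQ$ to $u_h$ and fixes the other seven cofactors. Let $zQ$ range over a box $\mathcal B$ whose sides are $\Lambda^{-B_2}$ times the size of $u_h$, with $B_2$ much larger than $B_1$. These translations move the box of $y$ by a negligible amount. So in \eqref{box} we may replace each $\rho(u_h)$ by its mean $\rho^*(u_h)$ over $u_h+(Q\cO\cap\mathcal B)$, while $\varphi$ changes by $o(1)$.

Let $\varsigma_Q$ be the density, relative to the class $1\bmod W$, of the uniform distribution on the units of $\cO/Q$ in that class. We claim that
\begin{equation}\label{local}
\rho^*=(\varphi+o(1))\,\varsigma_Q,
\end{equation}
up to an error which is negligible in mean square over $u_h$ and $Q$.

To see this, fix a translate of $\mathcal B$, and expand both sides in the additive characters $\chi$ of $\cO/Q$. The Fourier coefficient of $\varsigma_Q$ at a given $\chi$ does not depend on $Q$. Up to a negligible rescaling of the classes, that of $\rho^*$ is the mean of $\rho\bar\chi$ over the translate, which does not depend on $Q$ either. If $\chi$ has order at most $\Lambda^{B_3}$, apply theorem~\ref{mitsui} to one prime factor, keeping the others fixed. It shows that the coefficient of $\rho^*$ is that of $\varsigma_Q$ times the local mean of $\rho$, with an error smaller than any power of $1/\Lambda$.

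For both functions, the sum of the squared coefficients over all $\chi$ of order at most $n^{k_0}$ is $O_W(\Lambda^{2k})$. For $\rho^*$ this is the large sieve, which applies because the sides of $\mathcal B$ exceed $n^{k-3}\ge n^{2k_0}$. For $\varsigma_Q$ it follows from the bound $O_W(1/\#(\cO/\mathfrak q)^\times)$ for a character of conductor $\mathfrak q$. By \eqref{div}, a given $\chi$ of order greater than $\Lambda^{B_3}$ factors through $\cO/Q$ with probability $O_W(\Lambda^{-c_0B_3})$. Taking $B_3$ large proves \eqref{local}.

By \eqref{local} and H\"older's inequality, the average of the right side of \eqref{box} is
\[
\ll\E\big[\|\varsigma_Q-1\|_8^2\,\|\varsigma_Q\|_8^{14}\big]+o(1).
\]
Let $S$ be the sum of the reciprocals of the prime numbers which divide $Q$ but not $W$. Then $\varsigma_Q$ takes only the values $0$ and $\exp(O(S))$, and has mean $1$. For fixed $C_1$ and a suitable $C_2$, \eqref{div} gives
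\[
\E\big[\exp(C_1S)-1\big]\ll\sum_{q>1,\ (q,W)=1}C_2^{\,\#\{\text{prime factors of }q\}}\,q^{-1-c_0}+o(1).
\]
This is the tail of a convergent series, and is as small as we wish when $W$ is large.
\end{proof}

\section{Removal of the bad faces}\label{live}

We will apply proposition~\ref{equi} to functions about whose size nothing is known. For this we need a part of $X$ in which every face is typical. In this section and the next, implied constants do not depend on $\varepsilon$, $\delta$ or the choices made in proposition~\ref{equi}. A {\it configuration} is a triple, a flagged triple or a factorization, weighted by $\nu_0$, $\nu_1$ or $\mu$, respectively.

\begin{lemma}\label{prune}
Let $\varepsilon>0$, and let $\delta$ be sufficiently small. There is a set of good faces, called {\em live}, which contains the empty face, is closed under taking subfaces, and has the following property. Call a configuration live if all its faces are live and, in the case of a factorization, no two of its primes are associated. Then, for every live face $S$, the configurations which contain $S$ and are not live have mass at most $\varepsilon\,\nu(S)$. For factorizations this is asserted only for top faces $S$.
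\end{lemma}

\begin{proof}
Order the types so that flagged types come before plain ones, and within each class larger $J$ come first. Fix a kind of configuration and two positions of faces $S,S'$ in it, with $S'\not\subset S$. For a function $u\ge0$ on the faces of the type of $S'$, let $\mathsf Au(S)$ be the integral of $u(S')/\nu(S)$ over the configurations which contain $S$ and have no bad face. We claim that
\begin{equation}\label{ABR}
\mathsf Au(S)\le\mathsf Bu(S_0)+|\mathsf Ru(S)|.
\end{equation}
Here $S_0$ is a subface of $S$ whose type comes after that of $S'$, $\mathsf B$ is a positive linear operator of norm $O(1)$, and $\mathsf R$ is a linear operator of norm $O(\delta)$. Let $J,J'$ be the sets of parameters of $S,S'$. There are five cases.
\begin{itemize}
\item[-] For triples, and for two flagged faces of a flagged triple, the parameters are independent (given the flag). Take for $\mathsf B$ the conditional expectation onto $S_0=S\cap S'$.
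\item[-] For a flagged triple with $S'$ plain, use (C), with $S_0=x_{J\cap J'}$.
\item[-] For a flagged triple with $S$ plain and $S'$ flagged, take $S_0=S$ and $\mathsf B=\mathsf A$. This operator is bounded because $\bar1\le2$ on good faces.
\item[-] For a factorization in which $S'$ is plain or belongs to the same $\pi_i$ as $S$, (A) reduces us to the preceding cases.
\item[-] For a factorization in which $S'$ belongs to another $\pi_j$, regard $u$ as a function on good top faces and use (B). Take $S_0=x_J$, and let $\mathsf Bu$ be a constant multiple of the conditional expectation of $\int\bar u\,ds$.
\end{itemize}

For a good face $S$, let $z(S)\nu(S)$ be the mass of the configurations in question which contain $S$ and have a bad face or two associated primes. The function $z$ is bounded, by $\bar1\le2$ and by (A) with $f=g=1_S$. Its mean is $O(\delta)$, so $\|z\|=O(\sqrt\delta)$.

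Fix $\varepsilon'>0$, and consider the following equation for a function $u$ on the faces of all types:
\[
u=1_{\rm bad}+\frac1{\varepsilon'}\Big(z+\sum\mathsf Bu+\sum|\mathsf Ru|\Big).
\]
The sums run over all the operators above. The operator $\sum\mathsf B$ is nilpotent, so $1-\sum\mathsf B/\varepsilon'$ has a positive inverse of norm $O_{\varepsilon'}(1)$. For small $\delta$, the contraction principle gives a solution $u\ge0$ with $\|u\|=O_{\varepsilon'}(\sqrt\delta)$.

Call a face live if $u<1$ on all its subfaces. The empty face is live. Let $S$ be live. A configuration containing $S$ which is not live is either counted by $z$, or has a face $S'\not\subset S$ with $u(S')\ge1$. By \eqref{ABR} and the equation for $u$, the relative mass of these configurations is at most $z(S)+\sum\mathsf Au(S)=O(\varepsilon')$. It remains to choose $\varepsilon'$ small enough.
\end{proof}

We continue to assume that $\delta$ is small in terms of $\varepsilon$. Call a function on flagged triples {\it split} if, for each $\kappa$, it is a sum of three functions on top faces.

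\begin{lemma}\label{repro}
Let $F$ be a split function on flagged triples, or the sum of $G$ and a trivial function on $X$. Let $\mathcal N$ be its $L^2$-norm on the live configurations. Then there are functions $F_J,F_J'$ for $|J|=2$, supported on the live top faces, respectively on the live plain faces, and of norm $O(\mathcal N)$, such that
\[
\Big|F-\sum_JF_J\Big|\le\sqrt\varepsilon\,\sum_JF_J'
\]
on the live configurations. In the second case these functions may depend on the point $\zeta\in\Gamma$ near which $x$ lies.
\end{lemma}

\begin{proof}
Let $x$, or $(x,\pi)$, be live. In the first case, choose a second triple carrying $\pi$ at random. The alternating sum of $F$ over the eight mixtures of the two triples is zero. In the second case, choose a random parameter in each box which does not contain a parameter of $x$, and apply proposition~\ref{grid}(ii).

In both cases we get $F(x)=\sum c_{x'}F(x')$, with coefficients within $\varepsilon$ of constants. Each $x'$ consists of a face of $x$ and of random parameters of bounded density. By lemma~\ref{prune}, all the $x'$ are live with probability $1-O(\varepsilon)$.

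Let $F^0$ agree with $F$ on the live configurations and vanish elsewhere. Averaging over this event and using the Cauchy--Schwarz inequality, we get
\[
F(x)=\sum{\rm const}\cdot\E F^0(x')+O\Big(\sqrt\varepsilon\,\sum\big(\E F^0(x')^2\big)^{1/2}\Big).
\]
Each $\E F^0(x')$ and each $(\E F^0(x')^2)^{1/2}$ is a function of a face of $x$, of norm $O(\mathcal N)$. Assign each to a face with $|J|=2$ containing that face, and restrict to the live faces.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We fix a sufficiently small $\varepsilon$, and then $\delta$ and $X$ as above.

\begin{prop}\label{key}
There is no pair $(\Phi,\psi)$, with $\Phi-G$ trivial on $X$ and $\psi$ split, such that
\begin{equation}\label{eq}
\Phi(x)+\sum_{i=1}^{2k}\psi(x,\pi_i)=0
\end{equation}
for all live factorizations.
\end{prop}

\begin{proof}
We first note an inequality on $I$. For $h_1,h_2\in L^2(I)$, let $\alpha_\kappa\cdot s+\beta_\kappa$ be the orthogonal projection of $h_\kappa$ onto the affine functions. Then, for $h_0\in\R$,
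\begin{equation}\label{gap}
\begin{split}
\sum_\kappa\|h_\kappa-\alpha_\kappa\cdot s-\beta_\kappa\|^2&+\Big(h_0+\sum_\kappa\big(\alpha_\kappa\cdot\lambda_\kappa(\zeta)+k\beta_\kappa\big)\Big)^2\\
&\ll\int\Big(h_0+\sum_ih_{\kappa(i)}(s_i)\Big)^2d\omega^\zeta.
\end{split}
\end{equation}
Indeed, the right side is the sum of a coercive form and a compact form, so it is bounded below on the orthogonal complement of its kernel. On the kernel, $h_\kappa(s)+h_\kappa(s')$ is almost everywhere a function of $s+s'$. Hence the $h_\kappa$ are affine there, and the left side vanishes.

Now let $(\Phi,\psi)$ satisfy \eqref{eq}, and let $\mathcal N$ be the sum of the norms of $\Phi$ and $\psi$ on the live configurations. We will construct another solution for which this sum is $O(\sqrt\varepsilon\,\mathcal N)$.

Let $\Phi^\circ=\sum\Phi_J$ and $\psi^\circ=\sum\psi_J$ be the approximations given by lemma~\ref{repro}. Work near a fixed $\zeta$. Put $F_i=\psi^\circ$ for $i>1$. Let $F_1$ be the sum of $\psi^\circ$ and of the $\Phi_J$, each regarded as a function on the live top faces. Then
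\[
\int_\zeta\Big(\sum_iF_i(x,\pi_i)\Big)^2d\mu=O(\varepsilon\mathcal N^2).
\]
On the live factorizations this follows from \eqref{eq}, lemma~\ref{repro} and (A). On the others it follows, term by term, from lemma~\ref{prune}.

Expand the square. Use (A) for the terms with $i=j$ and (B) for the others. By (C),
\[
\int_\zeta F_i^2\,\bar\omega_i\,d\nu_1=\int_\zeta(F_i-\bar F_i)^2\,\bar\omega_i\,d\nu_1+\int_\zeta\int\bar F_i^2\,\omega_i\,ds\,d\nu_0+O(\delta\mathcal N^2).
\]
We obtain
\[
\sum_i\int_\zeta(F_i-\bar F_i)^2\,\bar\omega_i\,d\nu_1+\int_\zeta\int\Big(\sum_i\bar F_i(x,s_i)\Big)^2d\omega^\zeta\,d\nu_0=O(\varepsilon\mathcal N^2).
\]
Both terms are non-negative. The first shows that $\psi^\circ-\overline{\psi^\circ}$ has norm $O(\sqrt\varepsilon\,\mathcal N)$ in $L^2(\nu_1)$. In the second, lemma~\ref{prune} and $|\bar1-1|\le\delta$ allow us to replace $\bar F_1$ by $\overline{\psi^\circ}+\Phi^\circ$.

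For each $\kappa$, let $\alpha_\kappa(x)\cdot s+\beta_\kappa(x)$ be the affine projection of $\overline{\psi^\circ}(x,\cdot)$. The functions $\alpha_\kappa$ and $\beta_\kappa$ are sums of functions of two parameters, of norm $O(\mathcal N)$. Put
\begin{align*}
\psi'(x,\pi)&=\psi(x,\pi)-\alpha_\kappa(x)\cdot s(m)-\beta_\kappa(x),\\
\Phi'(x)&=\Phi(x)+\sum_\kappa\big(\alpha_\kappa(x)\cdot\lambda_\kappa(x)+k\beta_\kappa(x)\big).
\end{align*}
Then $\psi'$ is split and $\Phi'-G$ is trivial. Since the sizes of the factors of $v_\kappa$ add up to $\lambda_\kappa(x)$, the pair $(\Phi',\psi')$ satisfies \eqref{eq} exactly.

Apply \eqref{gap} for each $x$, with $h_0=\Phi^\circ(x)$ and $h_\kappa=\overline{\psi^\circ}(x,\cdot)$. As $\lambda_\kappa(x)=\lambda_\kappa(\zeta)+O(\delta)$, we find that $\Phi'$ has norm $O(\sqrt\varepsilon\,\mathcal N)$ on the live triples. We get the same bound for $\overline{\psi^\circ}-\alpha_\kappa\cdot s-\beta_\kappa$ in $L^2(\nu_0\times ds)$. Replacing $s$ by the centre of its cube costs $O(\delta\mathcal N)$, and (C) then transfers this bound to $L^2(\nu_1)$. So $\psi'$ too has norm $O(\sqrt\varepsilon\,\mathcal N)$ on the live flagged triples.

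Since $\varepsilon$ is small, we have at least halved $\mathcal N$. By iteration we obtain functions $\Phi^{(j)}$, with $\Phi^{(j)}-G$ trivial, which tend to zero at every live triple. Choose one random parameter in each box. By lemma~\ref{prune}, applied to the empty face, the resulting grid $\Gamma'$ consists of live triples with probability $1-O(\varepsilon)>0$. On such a grid $G$ is a limit of trivial functions, and is therefore trivial. This contradicts proposition~\ref{grid}(i).
\end{proof}

\begin{proof}[Proof of theorem~\ref{tri}]
It suffices to find $\eta$ on $X$ as in proposition~\ref{crit}. Suppose that there is none. By linear algebra, there is then an identity on $X$ of the form
\begin{equation}\label{dual}
G(x)+(\text{trivial function})+\sum_{|J|=2}\ \sum_\tau\chi_{x_J,\tau}(\tau(x))=0.
\end{equation}
Here $\chi_{x_J,\tau}:L^\times\to\R$ is a homomorphism. The field $L$ is $K$ if $J=\{a,c\}$, and otherwise it is $K(z)$, where $z$ is the root which defines $\tau$.

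By Dirichlet's unit theorem, each $\chi$ is a combination of the logarithms of the archimedean absolute values of $L$ and of a sum $\sum_{\mathfrak P}\chi_{\mathfrak P}\ord_{\mathfrak P}$. The archimedean terms contribute a trivial function. We examine the other terms on a factorization with no associated primes.

For $J=\{a,c\}$ we have $\tau=v_\kappa/H$. Its contribution is a function of $x_J$ plus a sum of functions of $(x_J,m_i)$.

Let $J=\{c,y\}$; the remaining case is the same. Then $M\tau=a'-z'$, where $z'=Mz$ is a root of $v_\kappa$, regarded as a polynomial in $a'$ with coefficients in $\cO$. By Gauss's lemma, the number
\[
o_{\mathfrak P}=\ord_{\mathfrak P}(a'-z')-\min(0,\ord_{\mathfrak P}z')
\]
satisfies $0\le o_{\mathfrak P}\le\ord_{\mathfrak P}(v_\kappa)$. So it vanishes unless $\mathfrak P$ divides one of the factors $m_i$ of $v_\kappa$. In that case it equals $\min(o_{\mathfrak P},\ord_{\mathfrak P}m_i)$, which depends only on $x_J$ and on $a'\bmod m_i$. The contribution is therefore a function of $x_J$ plus a sum of functions of $(x_J,\pi_i)$.

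Thus \eqref{dual} takes the form \eqref{eq}, which contradicts proposition~\ref{key}. Hence no non-zero homology class annihilates the image of $\reg_C$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}]
We may assume $g\ge1$. Then $F=\bar K(C)$ has degree $e\in\{2,3,4\}$ over a subfield $E=\bar K(t)$. We make a Tschirnhaus transformation. In the projective space of the $E$-vector space $F$, let $V$ be the locus on which the first $e-2$ elementary symmetric functions of the conjugates vanish. For $e\le3$ this is a line, and for $e=4$ it is a smooth conic. By Tsen's theorem, $V(E)$ is Zariski dense in $V$.

At a general point of $V$ the conjugates are distinct, and their $(e-1)$-st symmetric function is not zero. Choose such a point $\theta$ over $E$, and scale it to be integral over $\bar K[t]$. Then $F=E(\theta)$ and $\theta^e=A(t)\theta+B(t)$ with $A\ne0$, so theorem~\ref{tri} applies. Finally, a curve of genus $g$ has gonality at most $\lfloor(g+3)/2\rfloor$ over $\bar K$, which is at most four for $g\le6$.
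\end{proof}

\section{Variants}

\begin{corol}\label{rank}
Let $C$ be as in theorem~\ref{main} or theorem~\ref{tri}, and let $\mathfrak X$ be a regular proper model of $C$ over $\cO_K$. Then $K_4(\mathfrak X)$ has rank at least $g[K:\Q]$. If $g\ge1$, then $K_4(C_{\bar K})$ has infinite rank.
\end{corol}

\begin{proof}
By the theorems of Quillen and Harder \cite{Ha}, the groups $K_3'$ of the closed fibres are torsion. The localization sequence shows that $K_4(\mathfrak X)\to K_4(C)$ is surjective after tensoring with $\Q$. For the second assertion let $K$ grow, and note that base extension is rationally injective.
\end{proof}

\begin{corol}
Let $\mathcal A$ be an abelian variety of dimension at most three over a number field. Then the regulator $K_4^{(3)}(\mathcal A)\otimes\R\to H^1(\mathcal A(\C),\R(2))^+$ is surjective.
\end{corol}

\begin{proof}
We may extend the base field. Then $\mathcal A$ is isogenous to a product of Jacobians of curves of genus at most three. The Poincar\'e divisors give correspondences which identify the sum of the groups $H^1$ of these curves with $H^1(\mathcal A)$. The regulator commutes with correspondences, so the assertion follows from theorem~\ref{main}.
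\end{proof}

\end{document}
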